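\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Visibility, Convexity and the Stability of Redatuming\\ for the Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Redatuming moves sources and receivers from a boundary patch $\Gamma$ into a region where the metric is known, and it reduces to unique continuation from $\Gamma$. De Hoop, Kepley and Oksanen proved that this continuation is conditionally H\"older stable near a strictly convex $\Gamma$, and that it cannot be so unless every ray through the target meets $\Gamma$. We determine what the ray condition gives without convexity. For analytic metrics it implies H\"older stability. For Gevrey metrics of order $s$ it gives the modulus $\exp(-c|\log\eps|^{1/s})$, and for smooth metrics every negative power of $|\log\eps|$. These rates are optimal. On a simple manifold, H\"older stability fails exactly on the chords joining unobserved boundary points if the metric is analytic. For a generic smooth metric it fails on the whole convex hull of these points, and nowhere else if the dimension is two or the curvature is negative. We also prove H\"older stability for the complete redatuming problem.
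\end{abstract}

\noindent\textbf{Key words.} redatuming, unique continuation, conditional stability, wave equation

\noindent\textbf{AMS subject classifications.} 35R30, 35L05, 35B60

\section{Introduction}

This paper concerns the stability of redatuming for the wave equation. Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, of dimension $n\ge2$, and write $P=\p_t^2-\Delta_g$. For a boundary source $f$ and an interior source $H$, let $u^f$ and $w^H$ be the waves that vanish for $t<0$ and satisfy
\[
Pu^f=0,\quad \p_\nu u^f=f,\qquad\qquad Pw^H=H,\quad \p_\nu w^H=0 .
\]
Measurements on a nonempty open set $\Gamma\subset\p M$ are modelled by the Neumann-to-Dirichlet map $\Lambda^{2T}f=u^f|_{(0,2T)\times\Gamma}$, $f\in L^2((0,2T)\times\Gamma)$. The metric is known in a relatively open set $N\subset M$ with $N\cap\p M=\Gamma$, and $d(x,\Gamma)$ is measured along paths in $N$. For an open set $\Omega\Subset N$ and $S>0$ we put
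\[
\cL^SH=w^H|_{(0,S)\times\Omega},\qquad H\in L^2((0,S)\times\Omega).
\]
De Hoop, Kepley and Oksanen \cite{HKO} studied the following problem.
\begin{itemize}
\item[(P)] \emph{Recover $\cL^S$ from $\Lambda^{2T}$ and $g|_N$.}
\end{itemize}
They solved it constructively for $S=T/2$, by first moving the receivers and then the sources. Each step is a time-windowed instance of the next problem.
\begin{itemize}
\item[(UC)] \emph{Recover a solution of $Pu=0$ in $(-T,T)\times N$, near a given point $p$, from its Cauchy data on $\Sigma=(-T,T)\times\Gamma$.}
\end{itemize}
For solutions $u\in H^2((-T,T)\times N)$ we use their quantities
\[
A=\norm{u}_{H^1((-T,T)\times N)},\qquad F=\norm{u}_{H^{3/2}(\Sigma)}+\norm{\p_\nu u}_{H^{1/2}(\Sigma)} .
\]
We call (UC) \emph{H\"older stable at $p$} if there are a neighborhood $U$ of $p$, $\kappa\in(0,1)$ and $C>0$ such that all solutions satisfy
\begin{equation}\label{holder}
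\norm{u}_{H^1(U)}\le C(F+A^{1-\kappa}F^\kappa).
\end{equation}
The main stability result of \cite{HKO} is \eqref{holder} at the points $p=(0,x_0)$, $x_0\in\Gamma$, of a strictly convex $\Gamma$. It is also shown there that $\kappa=1$ is impossible in general, and that \eqref{holder} fails if some ray passes through $U$ and misses $\overline\Sigma$. The sufficient condition is much stronger than the necessary one. It is natural to ask whether the ray condition alone implies \eqref{holder}.

The answer depends on the regularity of the metric. Call $p$ \emph{visible} if every ray through $p$ leaves $N$ through $\Sigma$, in the future or in the past. If $p=(0,x_0)$ is visible, $A\le1$ and $F\le\eps$, we prove that
\[
\norm{u}_{H^1(U)}\le
\begin{cases}
C\eps^\kappa & \text{if $g$ is analytic in $N$},\\
C\exp(-c|\log\eps|^{1/s}) & \text{if $g$ is Gevrey of order $s$ in $N$},\\
C_k|\log\eps|^{-k}\ \text{ for all $k$} & \text{if $g$ is smooth}
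\end{cases}
\]
(Theorem \ref{thm:main}). No convexity is assumed, and $p$ may be far from $\Gamma$. The last two rates are optimal (Theorem \ref{thm:sharp}), so for smooth metrics the answer is no. We then locate the points where H\"older stability fails on a simple manifold (Theorem \ref{thm:generic}). For an analytic metric they fill the chords with both endpoints unobserved. For a generic smooth metric they fill the convex hull of the unobserved boundary, and this description is exact on surfaces and in negative curvature. Finally, we prove H\"older stability for both steps of (P) together (Theorem \ref{thm:redatum}), whereas the stability theory in \cite{HKO} covers the first step.

Earlier H\"older estimates for (UC) come from Carleman weights and need pseudoconvexity; see \cite{Bah,Isa,SU} and, recently, \cite{BOPZ}. Without it, the general result is logarithmic stability \cite{John,Leb,BKL,LL,FO}. Under the ray condition, Lipschitz estimates are known for waves whose initial data are supported in the target region \cite{BB,DEZ}, and for all waves when all rays are observed \cite{BLR}. In (UC) there may be large unobserved waves, and the issue is how much of them can be scattered into the target. To our knowledge, the results above are new. The connection between H\"older continuity and propagation of regularity goes back to John \cite{John}. Our positive result combines propagation of singularities with the low frequency estimate of Laurent and L\'eautaud \cite{LL}, which quantifies Tataru's theorem \cite{Tat}.

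Some questions remain. We do not compute the best exponent $\kappa$, and we do not treat borderline rays, such as those that only graze $\Gamma$. We make no use of reflections from $\p M\setminus\Gamma$, and our counterexamples are for (UC). For $n\ge3$ and unrestricted curvature we prove that generic instability fills the convex hull, but not that it is confined to it.

\section{Stability Theory for the Unique Continuation Problem}

We say that $g$ is of class $G^s$, $1\le s\le\infty$, if $N$ extends across $\Gamma$ to an analytic manifold $\tilde N$ without boundary, on which $g$ extends as an analytic ($s=1$), Gevrey-$s$ ($1<s<\infty$) or smooth ($s=\infty$) metric. The hypersurface $\Gamma$ need only be smooth. We write $\omega=\tilde N\setminus N$ for the open set attached along $\Gamma$. A \emph{ray} is a curve $\beta(t)=(t,\gamma(t))$, where $\gamma$ is a unit speed geodesic. A point $p\in(-T,T)\times N$ is \emph{visible} if every maximal ray in $\R\times\tilde N$ through $p$ meets $(-T,T)\times\omega$. The constants $C,c>0$ may change from line to line.

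\subsection{Conditional stability for UC without convexity conditions}

\begin{theorem}\label{thm:main}
Let $g$ be of class $G^s$. Suppose that $p=(t_0,x_0)$ is visible and that $|t_0|+d(x_0,\Gamma)<T$. Then $p$ has a neighborhood $U$ in $(-T,T)\times N$ such that every solution with $A\le1$ and $F\le\eps\le1/e$ satisfies
\[
\norm{u}_{H^1(U)}\le C\varrho(|\log\eps|).
\]
Here $\varrho(\mu)=\exp(-c\mu^{1/s})$ for some $c>0$ if $s<\infty$, and $\varrho(\mu)=\mu^{-k}$ for any fixed $k$ if $s=\infty$. In particular, if $s=1$, then (UC) is H\"older stable at $p$.
\end{theorem}

The condition on $d(x_0,\Gamma)$ places $p$ in Tataru's domain of uniqueness. It follows from visibility when $t_0=0$. The last claim follows from the first by homogeneity, since \eqref{holder} is trivial when $F\ge A/e$.

We begin with a reduction. Meeting $\omega$ is an open condition on a ray, and the directions at $p$ form a compact set. Hence the hypotheses persist when $T$ is slightly decreased and $\tilde N$ is replaced by a large relatively compact open subset. We make this replacement and keep the notation. Subtract from $u$ a function with $H^2$ norm at most $CF$ that has the same Cauchy data on the smaller $\Sigma$, and extend the difference by zero to $\omega$. Put
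\[
X=(-T,T)\times\tilde N,\qquad X_0=(-T,T)\times\omega .
\]
After division by a constant, we obtain a pair $(u,\lambda)$, with $\lambda=|\log\eps|\ge1$, such that
\begin{equation}\label{class}
u\in H^2(X),\qquad u|_{X_0}=0,\qquad \norm{u}_{H^1(X)}\le1,\qquad \norm{Pu}_{L^2(X)}\le e^{-\lambda}.
\end{equation}
It suffices to show that $\norm{u}_{H^1(U)}\le C\varrho(\lambda)$ for all such pairs. We call a quantity \emph{negligible} if it is at most $Ce^{-c\lambda}$, uniformly over \eqref{class}.

For the high frequencies we use the propagation of singularities. If $g$ is of class $G^s$ and $Pw=0$ in an open set, then over this set the $G^s$ wave front set $\WF_s(w)$ consists of null covectors and is invariant under the bicharacteristic flow. See \cite[Thms.~8.3.1, 26.1.1]{Hor} for $s=\infty$, \cite{Hor71} for $s=1$, and \cite{BK,Tan,Las} for $1<s<\infty$. Fourier transforms are taken in analytic coordinates near $x_0$.

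\begin{lemma}\label{lem:high}
There are cutoffs $\psi_\mu$, $\mu\ge1$, supported in an arbitrarily small neighborhood of $p$, bounded in $C^1$, and equal to one on a fixed neighborhood of $p$, such that \eqref{class} implies
\[
\norm{1_{\{|D|\ge\mu\}}(\psi_\mu u)}_{H^1}\le C(e^{-\lambda}+\varrho(\mu)).
\]
\end{lemma}

\begin{proof}
Fix a covector $\eta_0\neq0$ at $p$. Suppose first that it is null, and let $\beta$ be its ray. By visibility, and reversing time if necessary, there are $t_1<t_2<t_0$ with $\beta([t_1,t_2])\subset X_0$. Choose $\chi\in C_0^\infty(X\cap\{t>t_1\})$ equal to one near $\beta([t_2,t_0])$. The compact set $K=\supp(d\chi)\setminus X_0$ is disjoint from $\beta([t_1,t_0])$. Let $\mathcal R$ be the forward solution operator for a complete smooth extension of $(\tilde N,g)$. Then
\begin{equation}\label{split}
\chi u=\mathcal R(\chi Pu)+\mathcal R([P,\chi]u).
\end{equation}
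By the energy estimate, the first term is $O(e^{-\lambda})$ in $H^1(X)$. The function $[P,\chi]u$ is bounded in $L^2$ and supported in $K$.

There are a compact neighborhood $W$ of $p$ and a closed conic neighborhood $V$ of $\eta_0$ such that the rays of all null covectors in $W\times V$, traced back to the time $t_1$, stay in $X\setminus K$. For $h\in L^2(K)$, the wave $\mathcal Rh$ vanishes near $t=t_1$. Therefore
\begin{equation}\label{wf}
\WF_s(\mathcal Rh)\cap(W\times V)=\emptyset,\qquad h\in L^2(K).
\end{equation}
If $\eta_0$ is not null, take any $\chi\in C_0^\infty(X)$ equal to one near $p$, and $K=\supp(d\chi)$. Then \eqref{split} and \eqref{wf} hold again, for a small $W$ and a cone $V$ containing no null covectors. Finitely many of the cones $V$ cover $\R^{1+n}$. We shrink $W$ so that it serves for all of them and the corresponding functions $\chi$ equal one on $W$.

Let $s<\infty$. Choose $\theta_k\in C_0^\infty(W)$, equal to one on a fixed neighborhood of $p$, with $|\p^{\alpha+\alpha'}\theta_k|\le C_\alpha(C_\alpha k)^{|\alpha'|}$ for $|\alpha'|\le k$ \cite[Thm.~1.4.2]{Hor}. By \cite[Lemma 8.4.4]{Hor}, \eqref{wf} implies that for each $h\in L^2(K)$ there is an integer $m$ such that
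\[
|\widehat{\theta_k\mathcal Rh}(\eta)|\le m\,(mk^s/|\eta|)^k,\qquad \eta\in V,\quad k=1,2,\dots
\]
For fixed $m$, these inequalities define a closed, convex, symmetric set of functions $h$. By Baire's theorem one of these sets contains a ball about the origin. Thus $m$ can be chosen uniformly for $h$ in a bounded set. Using \eqref{split} in each cone, we get for $k\ge n+2$
\[
\norm{1_{\{|D|\ge\mu\}}(\theta_ku)}_{H^1}\le Ce^{-\lambda}+C\mu^{n+2}(C_1k^s/\mu)^k .
\]
For large $\mu$, take $\psi_\mu=\theta_k$ with $k=\lfloor(\mu/eC_1)^{1/s}\rfloor$. For bounded $\mu$ there is nothing to prove. If $s=\infty$, we use a single cutoff $\theta$, and the uniform boundedness principle gives $|\widehat{\theta\mathcal Rh}(\eta)|\le C_k|\eta|^{-k}\norm{h}_{L^2}$ in $V$.
\end{proof}

For the low frequencies we use \cite[Thm.~3.1]{LL}, which applies to every noncharacteristic surface for $P$ \cite[Remark 1.10]{LL}. Let $G_\lambda=e^{-D_t^2/\lambda}$ be convolution in $t$ with $(\lambda/4\pi)^{1/2}e^{-\lambda t^2/4}$. Fix an even $m\in C_0^\infty(-1,1)$ with $0\le m\le1$ and $m=1$ on $[-3/4,3/4]$, and put $m_\lambda=G_\lambda m$. In local coordinates, the cited result gives the following.

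\begin{quote}
Let $\phi$ be smooth, $\phi(z_0)=0$, and $|\p_t\phi|\ne|\nabla\phi|$ at $z_0$. For every small $R>0$ there are $\rho>0$ and $\sigma\in C_0^\infty$, equal to one near $z_0$, with this property. If $\vartheta\in C_0^\infty$ equals one near $\{\phi\ge2\rho\}\cap B(z_0,3R)$ and $\alpha>0$, then there are $C,\alpha',b>0$ such that, for large $\lambda$ and all $w\in H^2(\R^{1+n})$,
\begin{multline}\label{LL}
\norm{m_\lambda(D_t/b\lambda)[(G_\lambda\sigma)w]}_{H^1}\\
\le Ce^{\alpha\lambda}\big(\norm{(G_\lambda\vartheta)w}_{H^1}+\norm{Pw}_{L^2(B(z_0,4R))}\big)+Ce^{-\alpha'\lambda}\norm{w}_{H^1}.
\end{multline}
\end{quote}
We have dropped a bounded multiplier on the right and extended the estimate from $C_0^\infty$ by density.

Choose $T'<T$ with $|t_0|+d(x_0,\omega)<T'$, and $\chi_0\in C_0^\infty(-T,T)$ equal to one near $[-T',T']$.

\begin{lemma}\label{lem:low}
The function $v=G_\lambda(\chi_0u)$ is negligible in $H^1$ on a neighborhood of $p$.
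\end{lemma}

\begin{proof}
The function $v$ is bounded in $H^1(\R\times\tilde N)$ and vanishes on $\R\times\omega$. On $X'=(-T',T')\times\tilde N$, the function $Pv=G_\lambda(\chi_0Pu+[\p_t^2,\chi_0]u)$ is negligible in $L^2$. Let $Z$ be the relatively closed set of points of $X'$ that have no neighborhood on which $v$ is negligible in $H^1$.

We claim that there is no $z_0\in Z$ and no $\phi$ as in \eqref{LL} with $Z\subset\{\phi\le0\}$ near $z_0$. Suppose that there were. Take $R$ small, $\vartheta$ supported in $\{\phi>0\}\cap B(z_0,4R)$, and $w=\theta(x)v$, where the cutoff $\theta$ equals one on $B(z_0,5R)$. Near $\supp\vartheta$ the function $w$ is negligible, and elsewhere $G_\lambda\vartheta$ is negligible in $C^1$. So the bracket in \eqref{LL} is negligible, and for small $\alpha$ so is the whole right side.

For $|\tau|\le b\lambda/2$ and large $\lambda$ we have $m_\lambda(\tau/b\lambda)\ge1/2$. Hence the part of $(G_\lambda\sigma)w$ with these time frequencies is negligible. The Fourier transforms in $t$ of both $G_\lambda\sigma$ and $w$ contain the factor $e^{-\tau^2/\lambda}$. Their parts with $|\tau|>b\lambda/4$ are therefore negligible, in $C^1$ and $H^1$ respectively. It follows that the part of the product with $|\tau|>b\lambda/2$ is negligible too. Since $G_\lambda\sigma$ is bounded in $C^1$ and at least $1/2$ near $z_0$, we get $z_0\notin Z$. This proves the claim.

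Now let $r$ be less than the injectivity radius of $\tilde N$ at $x_1$, and suppose that $[t_1-r,t_1+r]\times\{x_1\}\subset X'\setminus Z$. Then $Z$ misses $\{t_1\}\times B(x_1,r)$. Otherwise, for small $\delta>0$, the function
\[
\Phi=\sqrt{(t-t_1)^2+\delta^2}+d(x,x_1)
\]
would attain a minimum less than $r$ on $Z$, at a point with $x\ne x_1$. There $|\p_t\Phi|<1=|\nabla\Phi|$, contrary to the claim. We apply this step by step along a path from $\omega$ to $x_0$. It shows that $Z$ contains no point $(t,x_0)$ with $|t|+d(x_0,\omega)<T'$. Thus $p\notin Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We replace the Gaussian filter by one that is flat near the origin. For a small neighborhood $U_1$ of $p$, the function $V(z)=v(\cdot+z,\cdot)$ is entire with values in $H^1(U_1)$, and $\norm{V(z)}\le Ce^{\lambda(\im z)^2/4}$. By Lemma \ref{lem:low}, it is negligible on a real interval $[-\delta,\delta]$. The harmonic measure of the arc of a half disk tends to zero at the center. So the two constants theorem gives $b>0$ such that $V(iy)$ is negligible, uniformly for $|y|\le b$. Define
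\[
\Pi=\sqrt{\frac\lambda{4\pi}}\int_{-b}^be^{-(D_t+\lambda y/2)^2/\lambda}\,dy,\qquad\text{so that}\qquad
\Pi(\chi_0u)=\sqrt{\frac\lambda{4\pi}}\int_{-b}^be^{-\lambda y^2/4}V(iy)\,dy .
\]
Then $\Pi(\chi_0u)$ is negligible in $H^1(U_1)$. The kernel of $\Pi$ is bounded by $C\lambda e^{-\lambda t^2/4}$. Its symbol takes values in $[0,1]$, and differs from $1$ by a negligible amount for $|\tau|\le\mu:=b\lambda/4$.

On a small neighborhood $U$ of $p$,
\[
u=\Pi(\chi_0u)-\Pi((\chi_0-\psi_\mu)u)+(1-\Pi)(\psi_\mu u).
\]
The first term is negligible. So is the second, by the kernel bound, because $\chi_0-\psi_\mu$ vanishes on a fixed neighborhood of $\overline U$. By Lemma \ref{lem:high}, the third has $H^1$ norm at most $Ce^{-c\lambda}+C\varrho(b\lambda/4)$. Decreasing the constant in $\varrho$ completes the proof.
\end{proof}

\subsection{Visibility is necessary for stability}

We recall the Gaussian beam argument of \cite[Section 2.2]{HKO}, in the form needed below. Embed $(M,g)$ in a closed manifold $\hat M$. By solving a Cauchy problem on $\hat M$, we find for each $h\in H^1((-T,T)\times M)$ a function $z$ with
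\begin{equation}\label{correct}
Pz=h,\qquad \norm{z}_{H^2}\le C\norm{h}_{H^1}.
\end{equation}

\begin{lemma}\label{lem:nec}
Suppose that $p\in(-T,T)\times N$ lies on a compact ray segment in $\R\times\hat M$ that misses $\overline\Sigma$ and has both endpoints outside $[-T,T]\times\overline N$. Then there are solutions with $A\le1$ and $F\to0$ whose $H^1$ norms on any given neighborhood of $p$ do not tend to zero.
\end{lemma}

\begin{proof}
Take a Gaussian beam $w_\lambda$ of high order along the segment, normalized in $H^1$ \cite{Ral}. Cut it off outside a thin tube and near the endpoints. Then $w_\lambda$ vanishes near $\overline\Sigma$, its $H^1$ norm near $p$ is bounded below, and $Pw_\lambda\to0$ in $H^1$ near $[-T,T]\times\overline N$. Now subtract the correction \eqref{correct}.
\end{proof}

\subsection{A counterexample to H\"older stability for smooth metrics}

Let $M$ be the closed unit disk and $N=M^\circ\cup\Gamma$. With Euclidean distances and a small $r>0$, put
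\[
Y=\{x_2=x_1\}\cup\{x_2=-x_1\le0\},\qquad
\Gamma=\{x\in\p M:\operatorname{dist}(x,Y)>3r\},
\]
and let $B$ be the ball of radius $3r$ about $x_*=(1/4,-1/4)$. The unobserved boundary consists of three short arcs around the points of $Y\cap\p M$. The point $x_*$ is interior to the triangle spanned by these points. We fix $r$ so small that no line through $\overline B$ meets two of the arcs or has both endpoints in one of them. Then all points of $\{0\}\times\overline B$ are visible for $T\ge3$, for every metric close to the Euclidean one in $C^2$.

For the Euclidean metric, Theorem \ref{thm:main} gives H\"older stability at $(0,x_*)$, although no convex function separates $x_*$ from $\p M\setminus\Gamma$. An arbitrarily small perturbation destroys this.

\begin{theorem}\label{thm:sharp}
Let $\varrho_0>0$ satisfy $\varrho_0(\mu)=O(\mu^{-k})$ for all $k$, and $\log\varrho_0(\mu)=o(\mu)$, as $\mu\to\infty$. There is $q\in C_0^\infty(\R)$, arbitrarily small in $C^\infty$, such that $g=(1+q(x_1))\,dx^2$ has the following property. For every $T$ and every open interval $I\subset(-T,T)$ there are solutions $u_j$ and numbers $\eps_j\to0$ with
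\[
A\le1,\qquad F\le\eps_j,\qquad \norm{u_j}_{L^2(I\times B)}\ge\varrho_0(|\log\eps_j|).
\]
If $\varrho_0(\mu)=\exp(-\mu^{1/s})$ with $1<s<\infty$, then $q$ is Gevrey of order $s$.
\end{theorem}

Since $\overline B$ is compact, it follows that the exponent $1/s$ in Theorem \ref{thm:main} cannot be increased, and that no rapidly decreasing $\varrho$ works for all smooth metrics.

\begin{proof}
We send a beam along the diagonal and let a thin layer reflect a part of it into $B$. Let $\delta>0$ be small compared with $r$, and consider real $q\in C_0^\infty(-\delta,\delta)$ with $\norm{q}_{C^2}\le\delta$. The constants below do not depend on $q$. Put $\eta_0=2^{-1/2}$ and $k=(1-\eta^2)^{1/2}$, for complex $\eta$ with $|\eta-\eta_0|\le2\delta$. Let $y(x_1;\eta)$ solve
\[
y''+\lambda^2(k^2+q)y=0,\qquad
y=\begin{cases}e^{i\lambda kx_1},&x_1\le-\delta,\\ ae^{i\lambda kx_1}+be^{-i\lambda kx_1},&x_1\ge\delta.\end{cases}
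\]
Then $y,a,b$ are holomorphic in $\eta$. With $k_q=(k^2+q)^{1/2}$, the functions $y_\pm=y\pm y'/(i\lambda k_q)$ satisfy
\[
y_\pm'=\pm i\lambda k_qy_\pm\mp\frac{k_q'}{2k_q}(y_+-y_-).
\]
By Gronwall's inequality, with an absolute constant $C_0$,
\begin{equation}\label{jost}
|y|+\lambda^{-1}|y'|+|a|+|b|\le Ce^{C_0\delta\lambda|\im\eta|},\qquad |x_1|\le\delta .
\end{equation}
The function
\[
v(x)=\int_{\eta_0-\delta}^{\eta_0+\delta}e^{i\lambda\eta x_2-\lambda(\eta-\eta_0)^2}y(x_1;\eta)\,d\eta
\]
solves $\Delta_gv+\lambda^2v=0$, and $\norm{v}_{L^2(M)}+\lambda^{-1}\norm{v}_{H^1(M)}\le C$.

\emph{Localization.} In each of the three ranges of $x_1$, $v$ is a sum of at most two integrals
\[
v_\ell=\int_{\eta_0-\delta}^{\eta_0+\delta}e^{i\lambda(\eta x_2+\ell k)-\lambda(\eta-\eta_0)^2}h(\eta)\,d\eta,\qquad \ell\in\{x_1,0,-x_1\},
\]
where $h$ obeys the bound \eqref{jost}. Since $k'(\eta_0)=-1$, we have $\im(\eta x_2+\ell k)=(x_2-\ell+O(\delta))\im\eta$. If $|x_2-\ell|\ge r$, we deform the contour to three sides of a rectangle of height $\delta$, in the half plane where $(x_2-\ell)\im\eta\ge0$. There the integrand is bounded by
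\[
C\exp\big(-\tfrac12\lambda|\im\eta||x_2-\ell|-\lambda(\re\eta-\eta_0)^2\big).
\]
Hence
\begin{equation}\label{tail}
|v_\ell|\le Ce^{-c\lambda}/|x_2-\ell|\qquad\text{for }|x_2-\ell|\ge r .
\end{equation}
The same holds for derivatives of order at most two. So $v$ is exponentially small in $C^2$ near $\overline\Gamma$. The solution $u=\lambda^{-2}e^{i\lambda t}v$ therefore has $A\le1$ and $F\le e^{-c_0\lambda}$ for large $\lambda$, with $c_0>0$ independent of $q$ and $T$.

Write $b_0=|b(\eta_0)|$. By \eqref{jost} and Cauchy's estimate, $|b|\ge b_0/2$ on the real interval $|\eta-\eta_0|\le cb_0/\lambda$. By Plancherel's formula, the term $v_{-x_1}$ has norm at least $cb_0^{3/2}/\lambda$ in $L^2(\R_{x_2})$. The ball $B$ contains the set where $|x_1-1/4|<r$ and $|x_2+x_1|<r$. Applying \eqref{tail} to $v_{-x_1}$ for $|x_2+x_1|\ge r$, and to $v_{x_1}$ in $B$, we obtain
\begin{equation}\label{lower}
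\norm{v}_{L^2(B)}\ge c\,b_0^{3/2}\lambda^{-1}-Ce^{-c\lambda}.
\end{equation}

\emph{Choice of $q$.} Now let $\eta=\eta_0$. For two functions $q$ and $\tilde q$, variation of constants and the Wronskian identity give
\begin{gather}
|y-\tilde y|+|b-\tilde b|\le C\lambda\norm{q-\tilde q}_{L^\infty},\label{lip}\\
2ik(b\tilde a-a\tilde b)=-\lambda\int(\tilde q-q)\,y\tilde y\,dx_1.\label{wronski}
\end{gather}
Fix a real nonzero $\psi\in C_0^\infty(-\delta,\delta)$ that lies in every Gevrey class of order greater than one. Since $\im(\bar yy')=\lambda k$, \eqref{jost} gives $|y|\ge c$. Thus $\norm{\psi y^2}_{L^2}\ge c$ and $\norm{\psi y^2}_{H^1}\le C\lambda$. By Plancherel's formula there are $|\xi|\le C\lambda$ and $\theta\in\{0,\pi/2\}$ with
\[
\Big|\int\psi\cos(\xi x_1+\theta)\,y^2dx_1\Big|\ge c\lambda^{-1/2}.
\]
Take $\tilde q=q+\alpha\psi\cos(\xi x_1+\theta)$ with $0<\alpha\le\lambda^{-3}$. For large $\lambda$, \eqref{lip} and \eqref{wronski} yield
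\[
|b|+|\tilde b|\ge c\lambda\alpha(\lambda^{-1/2}-C\lambda\alpha)\ge4\alpha .
\]
So one of $q$ and $\tilde q$ has $b_0\ge2\alpha$.

Starting from $q=0$, repeat this step at frequencies $\lambda_j\ge2^j$, with $\alpha_j=\varrho_0(c_0\lambda_j)^{1/2}$. Let $\lambda_j$ grow so fast that $C\lambda_j\sum_{i>j}\alpha_i\le\alpha_j$, with $C$ from \eqref{lip}. The limit $q$ is a subseries of $\sum\alpha_j\psi\cos(\xi_jx_1+\theta_j)$. It is smooth, and all the partial sums are as small as we like in $C^\infty$ if $\lambda_1$ is large. If $\varrho_0=\exp(-\mu^{1/s})$, then $\sum\alpha_j\lambda_j^m\le C^{m+1}m^{sm}$ for all $m\ge1$, so $q$ is Gevrey of order $s$. By \eqref{lip}, $q$ has $b_0\ge\alpha_j$ at the frequency $\lambda_j$. Put $\eps_j=e^{-c_0\lambda_j}$. For large $j$, \eqref{lower} gives
\[
\norm{u_j}_{L^2(I\times B)}\ge c\alpha_j^{3/2}\lambda_j^{-3}-Ce^{-c\lambda_j}\ge\alpha_j^2=\varrho_0(|\log\eps_j|).\qedhere
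\]
\end{proof}

\subsection{Convexity is necessary for generic metrics}

Let $(M,g)$ be \emph{simple}: the boundary is strictly convex, and any two points are joined by a unique geodesic, depending smoothly on its endpoints. The simple metrics on $M$ form an open set $\mathcal M$ in the $C^\infty$ topology. Let $N=M^\circ\cup\Gamma$, and suppose that $E=\p M\setminus\Gamma$ is nonempty and is the closure of its interior $E^\circ$ in $\p M$. We write $\conv_gE$ for the smallest closed geodesically convex set containing $E$. Let $Z_g$ be the set of $x\in M^\circ$ such that (UC) is not H\"older stable at $(0,x)$ for any $T$. It is closed in $M^\circ$.

\begin{theorem}\label{thm:generic}
\begin{itemize}
\item[(a)] If $g$ is of class $G^1$, then $Z_g$ consists of the points of $M^\circ$ that lie on a geodesic with both endpoints in $E$.
\item[(b)] There is a residual set of $g\in\mathcal M$ for which $Z_g\supset M^\circ\cap\conv_gE$. The same is true within each conformal class.
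\item[(c)] If $n=2$ or the sectional curvature is negative, then $Z_g\subset\conv_gE$.
\end{itemize}
\end{theorem}

Part (c) is a consequence of the classical Carleman method, and (b) shows that it is optimal for generic metrics.

Let $\cC_0$ be the union of the geodesics with distinct endpoints in $E^\circ$, with the endpoints removed. Let $\cC_{j+1}$ be the union of the segments with endpoints in $\cC_j$, and put $\cC_g=\bigcup_j\cC_j$. The closure of $\cC_g$ is convex and contains $E$, so it equals $\conv_gE$.

To prove (b) we scatter an unobserved beam repeatedly, absorbing the errors into the metric. Absorbing an error into a coefficient by division is a familiar device in counterexamples to uniqueness \cite{AB}; a version for real waves appears in \cite{LLZ}. The conformal change used at the end is as in \cite{DKN}.

\begin{lemma}\label{lem:beams}
Let $B\subset M^\circ$ be an open set meeting $\cC_g$, and let $m>n/2+2$ be an integer. There is $J$ with the following property. For every $L$ and all large $\lambda$, there are smooth metrics $g_\lambda$ conformal to $g$, and functions $v_\lambda\in C^\infty(M)$ vanishing near $\overline\Gamma$, such that $g_\lambda\to g$ in $H^m$ and
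\[
\norm{v_\lambda}_{H^1}\le1,\qquad \norm{v_\lambda}_{L^2(B)}\ge c\lambda^{-Jm},\qquad
\norm{(\Delta_{g_\lambda}+\lambda^2)v_\lambda}_{H^1}\le C\lambda^{1-L}.
\]
\end{lemma}

\begin{proof}
We write $\Delta=\Delta_g$. In this proof, $h=O(\lambda^a)$ means that $|\p^\alpha h|\le C_\alpha\lambda^{a+|\alpha|}$ for all $\alpha$.

\emph{Beams.} Extend $M$ to a slightly larger simple manifold, and let $(r,\theta)$ be polar normal coordinates about a point outside $M$. Let $a_0$ be a real cutoff $\zeta(\theta)$ divided by the square root of the volume density. Solve the transport equations $i(2\p_r+\Delta r)a_l=-\Delta a_{l-1}$ with zero data on a small sphere about the center. A \emph{beam} is a function
\[
w=\chi(r)\re\Big(e^{i\lambda r}\sum_{l=0}^L\lambda^{-l}a_l\Big),
\]
where $\chi$ is smooth and real. Its \emph{core} is the open set $\{\chi\zeta\ne0\}\subset M^\circ$, and its \emph{ends} are the set $\{r\in\supp\chi',\ \theta\in\supp\zeta\}$. These sets do not depend on $L$. The beam is supported in the closure of its core, and
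\[
(\Delta+\lambda^2)w=f+O(\lambda^{-L}),
\]
where $f=O(\lambda)$ is supported in the ends.

We use two kinds of thin beams, both vanishing near $\overline\Gamma$. The first follows a geodesic with endpoints in $E^\circ$, and has $\chi=1$ and no ends. The second follows a segment in $M^\circ$, and its ends lie in prescribed neighborhoods of the endpoints. In both cases the core contains the part of the geodesic in question that lies in $M^\circ$.

\emph{Chains.} For beams $w_1,\dots,w_J$ with cores $O_1,\dots,O_J$, put
\[
D_i=O_i\setminus\bigcup_{l<i}\overline{O_l},\qquad D=\bigcup_iD_i .
\]
The sets $D_i$ are open and disjoint. The boundary of an open set is nowhere dense, so every open set that meets a core meets $D$. We call the list a \emph{chain} if, for each $j$, the ends of $w_j$ lie in $\bigcup_{i<j}D_i$. Appending a beam does not shrink $D$.

If an open set $W$ meets $\cC_j$, then any chain, including the empty one, can be prolonged so that $D$ meets $W$. For $j=0$, append a beam of the first kind. For the induction step, let $W$ meet a segment with endpoints in $\cC_j$. These endpoints have neighborhoods $W_1,W_2$ such that every segment from $W_1$ to $W_2$ meets $W$. Prolong the chain so that $D$ meets both $W_1$ and $W_2$. Then append a beam of the second kind joining distinct points of $D\cap W_1$ and $D\cap W_2$, with ends in $D$. This proves the claim, and we fix a chain for which $D$ meets $B$.

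\emph{Absorbing the errors into a potential.} Put
\[
v=\sum_j\lambda^{-jm}w_j,\qquad f=\sum_j\lambda^{-jm}f_j,\qquad e=|\nabla v|^2+\lambda^2v^2 .
\]
The function $f$ is supported in a fixed compact subset of $D$. On $D_i$ we have $w_j=0$ for $j<i$, and $f_j=0$ for $j\le i$. So on compact subsets of $D_i$, with $\chi,a_0,r$ those of $w_i$,
\begin{equation}\label{local}
\begin{gathered}
v=\lambda^{-im}\big(\chi a_0\cos\lambda r+O(\lambda^{-1})\big),\qquad f=O(\lambda^{1-(i+1)m}),\\
e=\lambda^{2-2im}\big(\chi^2a_0^2+O(\lambda^{-1})\big).
\end{gathered}
\end{equation}
Hence $\gamma=-f/(2e)$, extended by zero, is smooth for large $\lambda$. It is $O(\lambda^{(i-1)m-1})$ on $D_i$, and $\gamma v=O(\lambda^{-m-1})$. The terms $\gamma|\nabla v|^2$ cancel in the identity
\[
f+(\Delta+\lambda^2)(\gamma v^2)=v\,\big(v\Delta\gamma+4\langle\nabla\gamma,\nabla v\rangle+2\gamma\Delta v-\lambda^2\gamma v\big).
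\]
Let $Q$ be the last bracket divided by $1+\gamma v$, and let $\tilde v=v(1+\gamma v)$. Then $Q\in C_0^\infty(M^\circ)$ is real, $Q=O(\lambda^{1-m})$, and
\[
(\Delta+\lambda^2-Q)\tilde v=O(\lambda^{-L}).
\]
In particular, $\lambda^{-2}Q\to0$ in $H^m$.

\emph{From the potential to a metric.} If $n=2$, take $g_\lambda=(1-\lambda^{-2}Q)g$ and $v_\lambda=\tilde v$. If $n\ge3$, put $\nu=4/(n-2)$ and solve
\[
-\Delta h+\lambda^2(h^{1+\nu}-h)+Qh=0
\]
on the closed manifold $\hat M$. For $z=h-1$ the equation reads
\[
(\nu-\lambda^{-2}\Delta)z=-\lambda^{-2}Q(1+z)-\big((1+z)^{1+\nu}-1-(1+\nu)z\big).
\]
The inverse of $\nu-\lambda^{-2}\Delta$ is bounded on the algebra $H^m(\hat M)$, uniformly in $\lambda$. The contraction principle gives a real solution with $z\to0$ in $H^m$, and it is smooth by elliptic regularity. For $g_\lambda=h^\nu g$ and $v_\lambda=\tilde v/h$ we have
\[
(\Delta_{g_\lambda}+\lambda^2)v_\lambda=h^{-1-\nu}\big(\Delta\tilde v-h^{-1}\tilde v\Delta h+\lambda^2h^\nu\tilde v\big)=h^{-1-\nu}(\Delta+\lambda^2-Q)\tilde v .
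\]
In both cases the upper bounds follow. The lower bound follows from \eqref{local} on a small ball in $B\cap D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
(a) Geodesics through interior points meet $\p M$ transversally. If $x$ is on no geodesic with both endpoints in $E$, then $(0,x)$ is visible for $T>\operatorname{diam}M$, and Theorem \ref{thm:main} applies. Conversely, $\cC_0\subset Z_g$ by Lemma \ref{lem:nec}. The closure of $\cC_0$ contains all geodesics with endpoints in $E$, and $Z_g$ is closed in $M^\circ$.

(b) Let $B$ run through a countable base of open subsets of $M^\circ$, let $k\in\mathbb N$, and define all norms by a fixed metric. Let $\mathcal H_{B,k}$ be the set of $g\in\mathcal M$ such that
\begin{equation}\label{baire}
\norm{u}_{L^2((-1/k,1/k)\times B)}\le k\norm{(\p_t^2-\Delta_g)u}_{H^1}^{1/k}
\end{equation}
for all $u\in C^\infty([-k,k]\times M)$ that vanish near $[-k,k]\times\overline\Gamma$ and satisfy $\norm{u}_{H^1}\le1$. This set is closed. If $x\in M^\circ\setminus Z_g$, then $g\in\mathcal H_{B,k}$ for some $B\ni x$ and some $k$. To see this, apply \eqref{holder} to $u-z$, with $z$ from \eqref{correct} and $h=Pu$.

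The set $\mathcal O_B=\{g\in\mathcal M:\cC_g\cap B\ne\emptyset\}$ is open. Indeed, each point of $\cC_g$ is reached by finitely many geodesic segments, and these depend continuously on $g$. Let $g\in\mathcal O_B$, and apply Lemma \ref{lem:beams} with $L>k(Jm+2)$. For large $\lambda$, the function $u=\lambda^{-2}e^{i\lambda t}v_\lambda$ violates \eqref{baire} for $g_\lambda$: the left side is at least $c\lambda^{-Jm-2}$, and the right side is at most $C\lambda^{-L/k}$. As $m$ is arbitrary, $\mathcal H_{B,k}\cap\mathcal O_B$ is nowhere dense.

Let $g$ belong to none of these countably many sets, and let $x\in M^\circ\cap\conv_gE$. Then $g\in\mathcal O_B$ for every $B\ni x$, and so $x\in Z_g$. The perturbations $g_\lambda$ are conformal, so the argument also works within a conformal class.

(c) Write $K=\conv_gE$ and let $x_0\in M^\circ\setminus K$. It suffices to find $f\in C^\infty(M)$ with $D^2f>0$ and a number $a$ with $f(x_0)>a>\max_Kf$. Indeed, $df\neq0$ on $\{f\ge a\}$, because a critical point of $f$ is a global minimum. Let $\psi=f-\delta t^2$ with $\delta>0$ small. On the compact set $\{\psi\ge a\}$ we have $|\p_t\psi|<|\nabla\psi|$, and $\p_t^2\psi+D^2f(\xi,\xi)>0$ for unit vectors $\xi$. Thus $\psi$ has strongly pseudoconvex level sets there. This set meets $\R\times\p M$ only in $\R\times\Gamma$. For large $T$, the standard Carleman estimate with the weight $e^{\mu\psi}$, $\mu\gg1$, gives \eqref{holder} on compact subsets of $\{\psi>a\}$; see \cite[Thm.~3.2.2]{Isa}, \cite{SU} and the proof of \cite[Lemma 2.1]{HKO}.

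In negative curvature, $d(\cdot,K)+\delta\,d(\cdot,x_0)^2$ is strictly convex on a slightly larger simple manifold. For small $\delta$ it separates $x_0$ from $K$, and we obtain $f$ by the smoothing theorem of \cite{GW}.

Let $n=2$. The directions from $x_0$ to $K$ form a compact connected subset of the circle that contains no antipodal pair. So some geodesic through $x_0$ misses $K$. Take polar coordinates, $g=dr^2+j^2d\theta^2$, about a point on this geodesic just outside $M$. Since $K$ is connected, we may orient $\theta$ so that $\theta(x_0)>\max_K\theta$. The level curves of $f_0=\theta+\delta e^{\mu r}$ are tangent to $\xi=\p_r-\delta\mu e^{\mu r}\p_\theta$, and
\[
D^2f_0(\xi,\xi)=\delta e^{\mu r}\big(\mu^2+2\mu\,\p_rj/j\big)+O(\delta^2).
\]
Choose $\mu$ large and then $\delta$ small. Then this is positive, and $f_0$ separates $x_0$ from $K$. We take $f=e^{\mu'f_0}$ with $\mu'$ large.
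\end{proof}

\section{Redatuming}

We return to a general $M$ and to the problem (P). Let $g_1,g_2$ be smooth metrics on $M$ that are equal to $g$ on $N$. Subscripts indicate which metric is used, and $\eps=\norm{\Lambda_1^{2T}-\Lambda_2^{2T}}_{L^2\to L^2}$.

\begin{theorem}\label{thm:redatum}
\begin{itemize}
\item[(i)] Let $r=\sup_{x\in\Omega}d(x,\Gamma)<T$ and $S=2T-2r$. If $\eps=0$, then $\cL_1^S=\cL_2^S$.
\item[(ii)] Let $\ell<T$ and $S=2T-2\ell$. Suppose that, for some open $N'\Subset N$, the problem (UC) in $(-\ell,\ell)\times N'$ is H\"older stable at every point of $\{0\}\times\overline\Omega$. Then
\[
\norm{\cL_1^S-\cL_2^S}_{L^2\to L^2}\le C\eps^\kappa,
\]
where $C$ and $\kappa>0$ do not depend on the metrics outside $N$.
\end{itemize}
\end{theorem}

By Theorem \ref{thm:main}, the hypothesis of (ii) holds if $g$ is of class $G^1$ and every geodesic through a point of $\overline\Omega$ leaves $N$ through $\Gamma$, in at least one direction, within a distance less than $\ell$. For smooth metrics it holds, with $\ell$ large, when a convex function as in the proof of Theorem \ref{thm:generic}(c) is available.

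Part (i) is a direct consequence of Tataru's theorem, and we record it because the window $2T-2r$ is optimal. For example, two flat cylinders of lengths $T$ and $2T$, observed at one end, have the same map $\Lambda^{2T}$. In the shorter one, a wave sent from the depth $r$ returns to that depth after the time $2T-2r$.

\subsection{Notation and techniques}

Assume the hypothesis of (ii), and fix a compact smooth domain $\Gamma'\subset\Gamma$ containing $\Gamma\cap N'$. Let $\cI$ denote integration in time from $0$. It commutes with the solution operators. For $f$ supported in $[0,2T]\times\Gamma'$ and $H$ supported in $[0,2T]\times\overline\Omega$,
\begin{equation}\label{energy}
\norm{u_j^{\cI f}}_{H^1((0,2T)\times N)}\le C\norm{f}_{L^2},\qquad
\norm{w_j^H}_{H^1((0,2T)\times N)}\le C\norm{H}_{L^2}.
\end{equation}
These bounds follow from the energy identity on $(M,g_j)$. For the first, one integrates the boundary term by parts in $t$ and uses the trace inequality near $\Gamma'$. The constants depend only on $g|_N$. In particular, we may assume that $\eps\le1$.

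\begin{lemma}\label{lem:step}
Let $\ell<\tau\le2T$ and $0<\delta\le1$. Suppose that $Pw=0$ in $(-\infty,\tau)\times N$, that $\p_\nu w=0$ on $(-\infty,\tau)\times\Gamma$, and that $w=0$ for $t<0$. If
\[
\norm{w}_{H^1((0,\tau)\times N)}\le1,\qquad \norm{w}_{L^2((0,\tau)\times\Gamma')}\le\delta,
\]
then $\norm{w}_{L^2((0,\tau-\ell)\times\Omega)}\le C\delta^{\kappa_1}$, where $C$ and $\kappa_1>0$ are independent of $w$ and $\delta$.
\end{lemma}

\begin{proof}
The wave $z=\cI^2w$ satisfies $\p_t^2z=\Delta_gz=w$ and $\p_\nu z=0$ on $\Gamma$. By elliptic regularity, it is bounded in $H^3((-\ell,\tau)\times N'')$ for any $N''\Subset N$. Its trace on $(-\ell,\tau)\times\Gamma'$ is thus bounded in $H^{5/2}$ and is $O(\delta)$ in $L^2$. By interpolation it is $O(\delta^{2/5})$ in $H^{3/2}$. Cover $[0,\tau-\ell]\times\overline\Omega$ by finitely many time translates of the neighborhoods in \eqref{holder}. This gives $\norm{z}_{L^2((0,\tau-\ell)\times\Omega)}\le C\delta^{c}$. Interpolating with the $H^3$ bound yields the estimate for $w=\p_t^2z$.
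\end{proof}

\subsection{Moving receivers}

Let $\tau=2T-\ell$, and define $L_jf=u_j^f|_{(0,\tau)\times\Omega}$ for $f\in L^2((0,\tau)\times\Gamma')$. Let $\norm{f}_{L^2}\le1$. The difference $w=u_1^{\cI f}-u_2^{\cI f}$ solves the homogeneous wave equation in $N$, and its Neumann trace on $\Gamma$ vanishes. Its Dirichlet trace on $(0,2T)\times\Gamma$ is $\cI(\Lambda_1^{2T}-\Lambda_2^{2T})f$. By \eqref{energy} and Lemma \ref{lem:step}, applied on $(0,2T)$,
\begin{equation}\label{receivers}
\norm{\cI(L_1-L_2)}_{L^2\to L^2}\le C\eps^{\kappa_1}.
\end{equation}

\subsection{Moving sources}

\begin{proof}[Proof of Theorem \ref{thm:redatum}]
Let $R$ be time reversal on $(0,\tau)$. Green's formula gives the reciprocity relation $w_j^H|_{(0,\tau)\times\Gamma'}=RL_j^*RH$, as in \cite[Section 3.3]{HKO}. Let $\norm{H}_{L^2}\le1$, and put $w=w_1^{\cI H}-w_2^{\cI H}$. This function solves the homogeneous wave equation in $N$, with zero Neumann trace on $\Gamma$. Since $R\cI=\cI^*R$,
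\[
w|_{(0,\tau)\times\Gamma'}=R\big(\cI(L_1-L_2)\big)^*RH .
\]
By \eqref{receivers}, this trace is $O(\eps^{\kappa_1})$ in $L^2$. Lemma \ref{lem:step} now gives $\norm{w}_{L^2((0,S)\times\Omega)}\le C\eps^{\kappa_1^2}$. By \eqref{energy}, $\p_t^2w$ is bounded in $L^2$. As $(\cL_1^S-\cL_2^S)H=\p_tw$ on $(0,S)\times\Omega$, interpolation proves (ii) with $\kappa=\kappa_1^2/2$.

For (i), repeat the two steps with $\Gamma'=\Gamma$, $\ell=r$ and $\eps=0$. In place of Lemma \ref{lem:step}, use Tataru's theorem \cite{Tat}: a solution in $(-\infty,\tau)\times N$ with zero Cauchy data on $(-\infty,\tau)\times\Gamma$ vanishes where $t<\tau-d(x,\Gamma)$.
\end{proof}

\end{document}
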